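\documentclass[reqno,10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\def\ch{\operatorname{ch}}
\def\rk{\operatorname{rk}}

\title{Generic Generation of Semistable Reflexive Sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a constant factor, how far a semistable reflexive sheaf on $\P^n$ may have to be twisted before its sections generate it at a general point. On the plane, Riemann-Roch shows that a twist of the order of the square root of the discriminant is enough. Hartshorne conjectured, and later proved, that a twist of this order gives a section of a rank two sheaf on $\P^3$. We prove a square root bound in every rank and every dimension, with a constant depending only on $n$ and with no reference to the higher Chern classes. A similar bound follows on any smooth polarized variety. The proof constructs sections on a thickened plane and extends them, with a pole of controlled degree, by applying Bogomolov's inequality to a universal extension.
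\end{abstract}

\maketitle

\section{Introduction}
Let $E$ be a reflexive sheaf of rank $r$ on complex projective space $\P^n$, $n\geq2$. We regard its Chern classes as numbers, and write
\[\mu(E)=\frac{c_1}{r},\qquad \Delta(E)=2rc_2-(r-1)c_1^2,\qquad \delta(E)=\frac{\Delta(E)}{r}=r\mu(E)^2-2\ch_2(E).\]
The number $\delta(E)$ is unchanged by twisting. Semistability will always mean slope semistability, and Bogomolov's inequality \cite{Bog} says that $\delta(E)\geq0$ for semistable $E$. We call $E$ \emph{generically generated} if its global sections span its fiber at a general point, or equivalently if there is an injection $\O^{\oplus r}\to E$.

\subsection{The first section}
To describe $E$ by the zeros of its sections, one needs to know which twist $E(t)$ first has any. For semistable $E$ on $\P^2$, Riemann-Roch gives sections once $t+\mu(E)$ is of the order of $\sqrt{\delta(E)}$. On $\P^3$ the Euler characteristic also involves $c_3$ and $H^2$, and the problem is much harder. The following was conjectured for vector bundles in \cite{H1}.

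\begin{theorem}[Hartshorne \cite{H2}]\label{hartshorne}
Let $E$ be a reflexive sheaf of rank $2$ on $\P^3$ with $c_1=0$ and $c_2\geq0$. Then $H^0(E(t))\neq0$ for $t>\sqrt{3c_2+1}-2$.
\end{theorem}

The twist at which a second independent section appears was studied by Roggero and Valabrega \cite{RV}, again in rank $2$ on $\P^3$. It is natural to ask whether the square root persists in general.

\begin{question}\label{q}
Does every semistable reflexive sheaf $E$ on $\P^n$, normalized to have slope near zero, acquire sections after a twist of the order of $\sqrt{\delta(E)}$? Is such a twist generically generated?
\end{question}

Some bound in terms of $n$, $r$ and $\delta$ exists by Maruyama's boundedness theorem \cite{Ma}, and effective bounds on cohomology can be obtained by induction on linear sections, as in \cite{EF}. We are not aware of an earlier bound of square root order for $n\geq4$, or for arbitrary rank on $\P^3$.

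\begin{remark}
No bound on Castelnuovo-Mumford regularity can answer Question \ref{q}. If $\Gamma\subset\P^2$ consists of $k$ points on a line, the Serre construction gives a semistable bundle $0\to\O\to E\to I_\Gamma\to0$ with $\delta(E)=2k$. Its restriction to the line has the quotient $\O(-k)$, so $E(t)$ is not globally generated for $t<k$.
\end{remark}

\subsection{Higher rank and dimension}
We answer both parts of Question \ref{q} affirmatively.

\begin{theorem}[see Theorem \ref{main}]\label{intromain}
There is a constant $C_n$, depending only on $n$, with the following property. If $E$ is a semistable reflexive sheaf of any rank on $\P^n$, then $E(t)$ is generically generated for every integer $t$ with
\[t+\mu(E)\geq C_n\bigl(1+\sqrt{\delta(E)}\bigr).\]
\end{theorem}

The order $\sqrt{\delta}$ is optimal for every $n\geq2$ and every rank $r\geq2$ (Proposition \ref{sharp}). Our constant is effective but far from sharp, and we do not recover the constant of Theorem \ref{hartshorne}. Reflexivity cannot be dropped, since the ideal sheaf of any finite subset of $\P^3$ has $\delta=0$.

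For a smooth projective $n$-fold $X$ with an ample divisor $H$, put
\[\mu(E)=\frac{c_1(E)H^{n-1}}{rH^n},\qquad \delta(E)=r\mu(E)^2-\frac{2\ch_2(E)H^{n-2}}{H^n}.\]

\begin{theorem}[see Section \ref{general}]\label{introX}
There is a constant $C$, depending only on $(X,H)$, such that for every $H$-semistable reflexive sheaf $E$ of rank $r$ on $X$, the sheaf $E(tH)$ is generically generated whenever $t+\mu(E)\geq C\sqrt{\delta(E)+r}$.
\end{theorem}

Theorem \ref{intromain} gives a lower bound for $h^0(E(t))$ to set against the upper bound of Le Potier and Simpson \cite[\S3.3]{HL}. It also gives a restriction theorem for curves that need be neither general nor complete intersections.

\begin{corollary}\label{cor}
Let $E$ be a semistable reflexive sheaf of rank $r$ on $\P^n$, and put $B=C_n(1+\sqrt{\delta(E)})+1$. There is a hypersurface $V$, possibly empty, of degree at most $2rB$ such that:
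\begin{itemize}
\item[(i)] $E$ is free on $\P^n\setminus V$.
\item[(ii)] If $E$ is locally free and $f:\Gamma\to\P^n$ is a map of degree $e$ from a smooth projective curve with $f(\Gamma)\not\subset V$, then every Harder-Narasimhan slope of $f^*E$ is within $Be$ of $\mu(E)e$.
\end{itemize}
Moreover, if $r=2$, some twist of $E$ has a section whose zero scheme is empty or of codimension $2$ and degree at most $\frac12\delta(E)+B^2$.
\end{corollary}

In particular, semistable rank two reflexive sheaves on $\P^n$ correspond under the Serre construction to subschemes of degree at most linear in the discriminant.

\subsection*{Method of Proof and Outline}
The obstacle to lifting sections from a plane is that $H^1(E(j))$ can be very large, and can be nonzero for $j$ far below $-\sqrt\delta$. Rather than bound the group containing the obstructions, we find a form of small degree that annihilates it.

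In Section \ref{thick} we count sections of $E(t)$ on a neighborhood of order $2t$ of a general plane. Only the splitting type and $c_2$ enter this count. In Section \ref{annihilator} we construct the annihilating form. The idea of destabilizing an extension by means of Bogomolov's inequality is due to Mumford (see \cite{Reid}) and Reider \cite{Re}. We apply it to all extension classes at once, on the blow-up of the plane, and obtain a single divisor whose degree is bounded independently of the dimension of $H^1$. In Section \ref{proof} we combine these steps into a bound valid for every reflexive sheaf, and then estimate the splitting type by an argument of Langer \cite{La}. Section \ref{general} treats other varieties, proves Corollary \ref{cor}, and shows that the exponent is optimal.

\section{Sections on a thickened plane}\label{thick}

\subsection{The splitting type}\label{setup}
Let $E$ be any reflexive sheaf of rank $r$ on $\P^n$, not necessarily semistable. It is locally free outside a set of codimension at least $3$. Write its restriction to a general line as $\bigoplus_l\O(a_l)$ with $a_1\geq\cdots\geq a_r$, and set
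\[w=\sum_l a_l^2,\qquad c=\frac w2-\ch_2(E).\]
Fix a general plane $\Pi$. Then $E$ is locally free along $\Pi$, and a general line of $\Pi$ has splitting type $(a_l)$. So does a general line meeting $\Pi$, since the condition is open and the lines meeting $\Pi$ form an irreducible family. We write $E_\Pi=E|_\Pi$ and $p(j)=h^0(\O_\Pi(j))$.

The following estimates are of a standard kind; compare \cite{EF}.

\begin{lemma}\label{plane}
For every integer $j$:
\begin{itemize}
\item[(i)] a subsheaf $G\subset E_\Pi$ of rank $s$ satisfies $h^0(G(j))\leq\sum_{l\leq s}p(a_l+j)$;
\item[(ii)] $h^0(E_\Pi(j))-h^1(E_\Pi(j))\geq\sum_{l\leq r}p(a_l+j)-c$.
\end{itemize}
In particular $c\geq0$.
\end{lemma}

\begin{proof}
For (i) we may assume $G$ saturated. On a general line $\ell\subset\Pi$, the sheaf $G|_\ell$ is a subsheaf of rank $s$ of $\bigoplus\O(a_l)$, so its $l$th splitting number is at most $a_l$. Now use $h^0(G(j))\leq\sum_{i\leq j}h^0(G|_\ell(i))$.

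Applying (i) to the dual of $E_\Pi$ and using Serre duality gives $h^2(E_\Pi(j))\leq\sum_lh^2(\O_\Pi(a_l+j))$. By Riemann-Roch, $\chi(E_\Pi(j))=\sum_l\chi(\O_\Pi(a_l+j))-c$. Subtracting gives (ii). Comparing (ii) with (i) for $G=E_\Pi$ gives $c\geq 0$.
\end{proof}

\subsection{The blow-up}\label{blowup}
Assume $n\geq3$. Let $\sigma:Y\to\P^n$ be the blow-up of $\Pi$, with exceptional divisor $Z\cong\Pi\times\P^{n-3}$, and let $H$ be the pullback of the hyperplane class. Projection from $\Pi$ makes $Y$ a $\P^3$-bundle over $\P^{n-3}$, and $F=H-Z$ is the pullback of the hyperplane class of the base. For $n=3$ this means $Y=\P^3$, $Z=\Pi$ and $F=0$.

The sheaf $\E=\sigma^*E$ is reflexive and is locally free near $Z$. It satisfies $\sigma_*\E=E$, and
\begin{equation}\label{pieces}
\E(tH-iZ)|_Z\cong E_\Pi(t-i)\boxtimes\O(i).
\end{equation}
For an integer $t>0$ let
\[W_t=H^0\bigl(\E(tH)\otimes\O_{2tZ}\bigr).\]
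The sheaf on the right is filtered by order of vanishing along $Z$, with graded pieces \eqref{pieces} for $0\leq i<2t$. Thus a nonzero $u\in W_t$ has an \emph{order} $i$, and a \emph{leading term} which is a nonzero section of \eqref{pieces}. By Lemma \ref{plane}(i),
\begin{equation}\label{order}
i\leq t+a_1.
\end{equation}
At the generic point of $Z$, the leading term spans a line in the $r$-dimensional $\C(Z)$-vector space $\E\otimes\C(Z)$.

\begin{proposition}\label{leading}
If $t\geq2\sqrt w$ and $t^2>4^{n-1}n!\,c$, then the leading terms of the elements of $W_t$ span $\E\otimes\C(Z)$.
\end{proposition}

\begin{proof}
Let $N_i=h^0(\P^{n-3},\O(i))$. The function $h^0-h^1$ is superadditive in short exact sequences, so \eqref{pieces} and Lemma \ref{plane}(ii) give
\begin{equation}\label{lower}
\dim W_t\geq\sum_{i=0}^{2t-1}N_i\Bigl(\sum_{l\leq r}p(a_l+t-i)-c\Bigr).
\end{equation}

Suppose the leading terms do not span. Then there is a saturated subsheaf $G\subset E_\Pi\boxtimes\O$ of rank $r-1$ such that every leading term of order $i$ is a section of $G(t-i,i)$. The direct image of $G(j,0)$ on $\P^{n-3}$ is a subsheaf of the trivial bundle $H^0(E_\Pi(j))\otimes\O$. By Lemma \ref{plane}(i) on a general fiber, its rank $\rho$ is at most $\sum_{l<r}p(a_l+j)$. A general projection embeds it in $\O^{\oplus\rho}$, so $h^0(G(j,i))\leq N_i\rho$. Hence
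\[\dim W_t\leq\sum_{i=0}^{2t-1}N_i\sum_{l<r}p(a_l+t-i).\]
Together with \eqref{lower} this gives
\[\sum_{i=0}^{2t-1}N_i\,p(a_r+t-i)\leq c\sum_{i=0}^{2t-1}N_i.\]
Since $|a_r|\leq t/2$, counting monomials shows that the left side equals $h^0(\O_{\P^n}(a_r+t))\geq(t/2)^n/n!$. The right side is $c\binom{2t+n-3}{n-2}\leq c(2t)^{n-2}$. So $t^2\leq4^{n-1}n!\,c$, a contradiction.
\end{proof}

\section{An annihilator for $H^1$}\label{annihilator}

The obstruction to extending an element of $W_t$ to $Y$ lies in $H^1(\E(-\Lambda))$, where $\Lambda=2tZ-tH$. This divisor is not nef for $n\geq4$, but it will be positive in a weaker sense, which is enough for Bogomolov's inequality.

\subsection{Slopes}\label{slopes}
For the moment let $Y$ be any smooth projective $n$-fold with an ample divisor $A$. For divisor classes $x,y$ put $(x,y)=xyA^{n-2}$. By the Hodge index theorem this form has exactly one positive direction. Let $\Lambda$ be a divisor such that
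\begin{equation}\label{positive}
(\Lambda,\Lambda)>0,\qquad(\Lambda,A)>0,\qquad\text{the curve class }\Lambda A^{n-2}\text{ is movable}.
\end{equation}
For a torsion-free sheaf $G$ define
\[\deg G=\frac{(c_1(G),\Lambda)}{(\Lambda,\Lambda)},\qquad e(G)=\frac{\ch_2(G)A^{n-2}}{(\Lambda,\Lambda)}.\]
Thus $\deg\O(\Lambda)=1$ and $e(\O(\Lambda))=\frac12$. In this section, slopes are taken with respect to $\deg$. Harder-Narasimhan filtrations exist for any movable class \cite{GKP}. We list the slopes of $G$ in decreasing order, repeating each according to the rank of the corresponding factor.

\begin{lemma}\label{bogomolov}
If $G$ is torsion-free with slopes $x_1\geq\cdots\geq x_{\rk G}$, then $2e(G)\leq\sum_ix_i^2$.
\end{lemma}

\begin{proof}
By additivity we may assume $G$ semistable. Since $2\ch_2=(c_1^2-\Delta)/\rk$, the Hodge index theorem reduces the claim to $\Delta(G)A^{n-2}\geq0$. This follows from the usual wall-crossing argument (compare \cite[\S7.3]{HL}), which we recall.

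Put $\Lambda_s=(1-s)A+s\Lambda$ and $\gamma_s=\Lambda_sA^{n-2}$ for $0\leq s\leq1$. Each $\gamma_s$ is movable, and $(\Lambda_s,\Lambda_s)>0$. We show by induction on the rank that $\Delta(G)A^{n-2}\geq0$ if $G$ is $\gamma_s$-semistable for some $s$. If $G$ is $\gamma_0$-semistable, this is Bogomolov's inequality.

Otherwise, the saturated subsheaves that destabilize $G$ for $\gamma_0$ have finitely many numerical first Chern classes, by Grothendieck's lemma \cite[Lemma 1.7.9]{HL}. Let $s_0\in(0,s]$ be the first parameter at which none of them destabilizes. Then $G$ is $\gamma_{s_0}$-semistable, and it is an extension of $\gamma_{s_0}$-semistable sheaves $G',G''$ of equal slope and of ranks $r',r''>0$. The class $\xi=c_1(G')/r'-c_1(G'')/r''$ is orthogonal to $\Lambda_{s_0}$, so $(\xi,\xi)\leq0$. We conclude from the inductive hypothesis and the identity
\[\frac{\Delta(G)}{r'+r''}=\frac{\Delta(G')}{r'}+\frac{\Delta(G'')}{r''}-\frac{r'r''}{r'+r''}\,\xi^2.\qedhere\]
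\end{proof}

\begin{proposition}\label{reider}
Assume \eqref{positive}. Let $\E$ be a reflexive sheaf on $Y$ with slopes $\mu_1\geq\cdots\geq\mu_r$, and put
\[\epsilon=\sum_l\mu_l^2-2e(\E).\]
If $\mu_1\leq\frac12$ and $\epsilon<\frac18$, there is an effective divisor $D$ with $\deg\O(D)\leq2\epsilon$ such that the map
\[H^1(\E(-\Lambda))\longrightarrow H^1(\E(D-\Lambda))\]
is zero.
\end{proposition}

\begin{proof}
Let $k=h^1(\E(-\Lambda))$, which we may assume positive. A basis of this group defines the universal extension
\begin{equation}\label{universal}
0\to\E\to\G\to\O(\Lambda)^{\oplus k}\to0,
\end{equation}
in which $\G$ is reflexive. Let $x_1\geq\cdots\geq x_{k+r}$ be the slopes of $\G$, and let
\[(z_1,\dots,z_{k+r})=(1,\dots,1,\mu_1,\dots,\mu_r),\qquad S_j=\sum_{i\leq j}(z_i-x_i).\]
By \eqref{universal}, a subsheaf of $\G$ of rank $j$ has degree at most $z_1+\cdots+z_j$. So $S_j\geq0$ at the ranks occurring in the Harder-Narasimhan filtration, and hence for all $j$ by concavity. Also $S_{k+r}=0$.

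Lemma \ref{bogomolov} gives $\sum x_i^2\geq2e(\G)=k+2e(\E)=\sum z_i^2-\epsilon$. Summing by parts,
\[\epsilon\geq\sum_i(z_i-x_i)(z_i+x_i)=\sum_{j<k+r}S_j\bigl((z_j-z_{j+1})+(x_j-x_{j+1})\bigr)\geq S_k(1-\mu_1).\]
Therefore $S_k\leq2\epsilon<\frac14$. Since all $x_i\leq1$, we get
\[x_k\geq1-S_k>\tfrac34,\qquad x_{k+1}=\mu_1+S_k-S_{k+1}<\tfrac34.\]
The Harder-Narasimhan filtration of $\G$ thus has a term $K$ of rank exactly $k$, and $\deg K=k-S_k$. If $K\cap\E$ were nonzero we would have $\deg K\leq k-\frac12$. Hence $K\to\O(\Lambda)^{\oplus k}$ is injective, and its determinant vanishes on an effective divisor $D$ with $\deg\O(D)=S_k$.

By Cramer's rule, the inclusion $\O(\Lambda-D)^{\oplus k}\to\O(\Lambda)^{\oplus k}$ lifts to $K$ on the open set where $K$ is locally free. The complement of this set has codimension at least $2$ and $\G$ is reflexive, so the inclusion lifts to $\G$ on all of $Y$. The pullback of \eqref{universal} to $\O(\Lambda-D)^{\oplus k}$ therefore splits, which is the assertion.
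\end{proof}

\subsection{A polarization of the blow-up}
We return to the notation of \S\ref{setup} and \S\ref{blowup}. Let $A=H+NF$, which is ample for every integer $N\geq1$. We have $H^{n-i}F^i=1$ for $i\leq n-3$, and $F^{n-2}=0$. So
\[h=(H,H),\qquad f=(H,F),\qquad g=(F,F)\]
are polynomials in $N$ with positive coefficients, of degrees $n-3$, $n-4$ and $n-5$, where a negative degree means the zero polynomial. Fix $N$, depending only on $n$, such that $h\geq5f$, and such that $f>2g$ if $n\geq4$. The divisor $L=2Z-H=H-2F$ then satisfies
\begin{equation}\label{numbers}
(L,L)\geq h/5,\qquad0<(L,H)\leq h,\qquad(L,Z)>0,\qquad(L,F)>0\ \text{ if }n\geq4.
\end{equation}
Let $\ell_0$ be the strict transform of a general line meeting $\Pi$, and $\ell_1$ that of a general line. For $n\geq4$ these classes are dual to the basis $Z,F$, so
\begin{equation}\label{movable}
LA^{n-2}=(L,Z)\,\ell_0+(L,F)\,\ell_1.
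\end{equation}
This also holds for $n=3$, where the second term is zero. Thus $\Lambda=tL$ satisfies \eqref{positive} for every integer $t>0$.

\begin{corollary}\label{form}
Put $T=\sqrt{1+w+c}$. There is a constant $b_n$, depending only on $n$, such that for every integer $t\geq15T$ some nonzero form on $\P^n$ of degree at most $b_nT^2/t$ annihilates $H^1(Y,\E(tH-2tZ))$.
\end{corollary}

\begin{proof}
Take $\Lambda=tL$, and put $\theta=\deg\O(H)$. By \eqref{numbers}, $0<\theta\leq5/t$. Both $\ell_0$ and $\ell_1$ move in covering families on which $\E$ has generic splitting type $(a_l)$. By \eqref{movable}, a subsheaf of $\E$ of rank $s$ therefore has degree at most $\theta(a_1+\cdots+a_s)$, with equality for $\E$ itself. In other words, the slopes $(\mu_l)$ are majorized by $(\theta a_l)$, so
\[\mu_1\leq\frac{5\sqrt w}{t}\leq\frac13,\qquad\sum_l\mu_l^2\leq\frac{25w}{t^2}.\]
Moreover
\[-2e(\E)=\frac{(2c-w)h}{t^2(L,L)}\leq\frac{10c}{t^2}.\]
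Hence $\epsilon\leq25T^2/t^2\leq\frac19$, and Proposition \ref{reider} applies.

Write the resulting divisor as $D\sim xZ+yF$, taking $y=0$ if $n=3$. Intersecting with the moving curves $\ell_0$ and $\ell_1$ shows that $x,y\geq0$. The bound on $\deg\O(D)$ reads
\[x(L,Z)+y(L,F)\leq50\,(L,L)\,T^2/t.\]
By \eqref{numbers}, $m=x+y$ is at most $b_nT^2/t$ for a suitable $b_n$. Finally, $mH-D\sim xF+yZ$ is effective, so there is a nonzero form of degree $m$ whose divisor on $Y$ contains $D$.
\end{proof}

\section{Generic generation on $\P^n$}\label{proof}

\subsection{Arbitrary reflexive sheaves}
The two previous sections combine to give a bound that needs no stability hypothesis.

\begin{theorem}\label{any}
There is a constant $C'_n$ such that, for every reflexive sheaf $E$ on $\P^n$ with invariants $w,c$ as in \S\ref{setup}, the twist $E(j)$ is generically generated for all $j\geq C'_n\sqrt{1+w+c}$.
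\end{theorem}

\begin{proof}
For $n=2$, Lemma \ref{plane} shows that the sections of $E(j)$ cannot lie in a subsheaf of rank $r-1$ once $p(a_r+j)>c$, and the claim follows.

Let $n\geq3$ and $T=\sqrt{1+w+c}$. Choose $t=\lceil\kappa T\rceil$, where $\kappa$ depends only on $n$ and is so large that Proposition \ref{leading} and Corollary \ref{form} apply and $b_nT^2/t\leq t/4$. Let $\phi$ be the form given by the corollary, of degree $m\leq t/4$. Let $u_1,\dots,u_r\in W_t$ have leading terms that are independent over $\C(Z)$. Multiplication by $\phi$ commutes with the coboundary map of
\[0\to\E(tH-2tZ)\to\E(tH)\to\E(tH)\otimes\O_{2tZ}\to0,\]
so each $\phi u_l$ extends to a section
\[v_l\in H^0\bigl(Y,\E((t+m)H)\bigr)=H^0\bigl(\P^n,E(t+m)\bigr).\]

The form $\phi$ vanishes to order at most $m$ along $Z$. By \eqref{order}, the orders of $\phi$ and $u_l$ add up to at most $m+t+a_1<2t$. Hence the leading term of $v_l$ along $Z$ is the product of the leading terms of $\phi$ and $u_l$. These products are independent over $\C(Z)$, so $v_1\wedge\cdots\wedge v_r\neq0$. Thus $E(t+m)$ is generically generated, and so is every higher twist.
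\end{proof}

\subsection{Bounding the splitting type}
It remains to compare $w$ and $c$ with $\delta$. For use in Section \ref{general} we allow a bounded amount of instability. For $M\geq0$, call $E$ \emph{$M$-semistable} if every nonzero subsheaf has slope at most $\mu(E)+M$ and every nonzero torsion-free quotient has slope at least $\mu(E)-M$. The next lemma and its proof are adapted from \cite[Theorem 3.1]{La}.

\begin{lemma}\label{variance}
Let $E$ be an $M$-semistable reflexive sheaf on $\P^n$ of rank $r$ and slope $\mu$. Then $v=\sum_l(a_l-\mu)^2$ satisfies $v\leq2\delta(E)+4M^2r$.
\end{lemma}

\begin{proof}
Blow up a general point of $\P^n$. The result is a $\P^1$-bundle over $\P^{n-1}$; let $H$ and $F'$ be the pullbacks of the two hyperplane classes. The Harder-Narasimhan filtration on the generic fiber extends to a filtration of the pullback of $E$ with torsion-free factors $G_i$. Here $G_i$ restricts to $\O(\alpha_i)^{\oplus r_i}$ on a general fiber, and $\alpha_1>\alpha_2>\cdots$ are the distinct values of the $a_l$. Write
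\[c_1(G_i)=r_i\bigl(\alpha_iH+(\beta_i-\alpha_i)F'\bigr).\]

Let $S$ be the preimage of a general line of $\P^{n-1}$. It is a ruled surface with $H^2=HF'=1$ and $F'^2=0$. The torsion-free sheaf $G_i(-(\alpha_i+1)H)|_S$ has no cohomology on a general fiber. Its direct image is therefore zero and its first higher direct image has finite length, so its Euler characteristic is at most zero. By Riemann-Roch this Euler characteristic equals $-\Delta(G_i|_S)/2r_i$. Thus $\Delta(G_i|_S)\geq0$, and
\[2\ch_2(E)\leq\sum_ir_i(2\alpha_i\beta_i-\alpha_i^2).\]
Since $\sum r_i\alpha_i=\sum r_i\beta_i=r\mu$, this can be rewritten as
\begin{equation}\label{v}
v\leq\delta(E)+2\sum_ir_i(\alpha_i-\mu)(\beta_i-\mu).
\end{equation}

The $j$th step of the filtration determines a saturated subsheaf of $E$ of rank $s_j=\sum_{i\leq j}r_i$ and degree $\sum_{i\leq j}r_i\beta_i$. By hypothesis, $\sum_{i\leq j}r_i(\beta_i-\mu)\leq M\min(s_j,r-s_j)$. Summation by parts bounds the sum in \eqref{v} by
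\[M\sum_{s=1}^{r-1}\min(s,r-s)(a_s-a_{s+1})=M\sum_{l\leq r/2}(a_l-a_{r+1-l})\leq M\sum_l|a_l-\mu|\leq M\sqrt{rv}.\]
So $v\leq\delta(E)+2M\sqrt{rv}\leq\delta(E)+\frac v2+2M^2r$.
\end{proof}

Theorem \ref{intromain} is the case $M=0$ of the following.

\begin{theorem}\label{main}
There is a constant $C_n$ such that, for every $M$-semistable reflexive sheaf $E$ of rank $r$ on $\P^n$, the twist $E(t)$ is generically generated whenever
\[t+\mu(E)\geq C_n\Bigl(1+\sqrt{\max(\delta(E),0)}+M\sqrt r\Bigr).\]
\end{theorem}

\begin{proof}
After twisting we may assume $|\mu|\leq\frac12$. The $a_l$ are integers, so $|a_l-\mu|\geq|\mu|$ for every $l$, and therefore $w=v+r\mu^2\leq2v$. Also $2c=v+\delta(E)$. Lemma \ref{variance} gives
\[w+c\leq\tfrac{11}2\delta(E)+10M^2r,\]
and Theorem \ref{any} applies.
\end{proof}

\section{Other varieties, and optimality}\label{general}

\subsection{Proof of Theorem \ref{introX}}
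If $mH$ is very ample, the statement for $H$ follows from the statement for $mH$ applied to the sheaves $E(jH)$, $0\leq j<m$. So we may assume that $H=\pi^*\O(1)$ for a finite, hence flat, morphism $\pi:X\to\P^n$ of degree $d=H^n$. We may also assume that $\mu=\mu(E)$ satisfies $|\mu|\leq1$. Let $R=K_X+(n+1)H$ be the ramification class, and put $\rho=RH^{n-1}/d\geq0$. Implied constants below depend only on $(X,H)$.

The sheaf $E'=\pi_*E$ is reflexive of rank $rd$. By Grothendieck-Riemann-Roch,
\[\mu(E')=\mu-\frac\rho2,\qquad2\ch_2(E')=2\ch_2(E)H^{n-2}-c_1(E)RH^{n-2}+O(r).\]
If $G\subset E'$ is a nonzero semistable subsheaf, then $\pi^*G$ is semistable \cite[Lemma 3.2.2]{HL} and has a nonzero map to $E$. So $\mu(G)\leq\mu$. The same argument applied to $(E')^\vee=\pi_*(E^\vee(R))$ shows that the torsion-free quotients of $E'$ have slope at least $\mu-\rho$. Thus $E'$ is $\frac\rho2$-semistable.

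Write $c_1(E)=r\mu H+\xi$, so that $\xi H^{n-1}=0$. The Hodge index theorem and Bogomolov's inequality give
\[0\leq-\xi^2H^{n-2}\leq rd\,\delta(E).\]
By Cauchy-Schwarz, $\xi RH^{n-2}=O(\sqrt{r\delta(E)})$. It follows that $\delta(E')=O(\delta(E)+r)$.

By Theorem \ref{main}, $E'(t)$ is generically generated for $t+\mu\geq C\sqrt{\delta(E)+r}$, with $C$ depending only on $(X,H)$. Since $\pi^*E'\to E$ is surjective, so is $E(tH)$.\qed

\subsection{Proof of Corollary \ref{cor}}
Let $t$ be the least integer allowed by Theorem \ref{intromain}, so that $t+\mu(E)\leq B$. Choose an injection $\O(-t)^{\oplus r}\to E$. Its determinant defines a hypersurface of degree $r(t+\mu(E))\leq rB$. Away from this hypersurface the injection is an isomorphism in codimension one, hence an isomorphism by reflexivity. The dual $E^\vee$ is semistable with the same $\delta$, and gives a second hypersurface in the same way. Let $V$ be the union of the two. This proves (i).

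If $f(\Gamma)\not\subset V$, then $f^*(E(t))$ is generically generated, so all slopes of $f^*E$ are at least $-te\geq(\mu(E)-B)e$. The dual gives the upper bound in (ii).

Finally let $r=2$, and let $t_0$ be the least integer with $H^0(E(t_0))\neq0$. Then $0\leq t_0+\mu(E)\leq B$. By minimality, a nonzero section of $E(t_0)$ vanishes on no divisor. Its zero scheme has degree
\[c_2(E(t_0))=\tfrac12\delta(E)+(t_0+\mu(E))^2\leq\tfrac12\delta(E)+B^2.\]
This completes the proof.\qed

\begin{proposition}\label{sharp}
For all $n\geq2$, $r\geq2$ and $q\geq1$, there is a semistable reflexive sheaf $E$ of rank $r$ on $\P^n$, with $\mu(E)=0$ and $\delta(E)=6q^2$, such that $E(t)$ is not generically generated for $t<q$.
\end{proposition}

\begin{proof}
Let $E_q$ be the kernel of the map $\O(q)^{\oplus3}\to\O(3q)$ given by $x_0^{2q},x_1^{2q},x_2^{2q}$. It is reflexive of rank $2$. The map is surjective outside a set of codimension at least $3$, so $c_1(E_q)=0$ and $\ch_2(E_q)=-3q^2$. The syzygies of a regular sequence are generated by the Koszul relations, so $H^0(E_q(t))=0$ for $t<q$. In particular $E_q$ is stable. Take $E=E_q\oplus\O^{\oplus(r-2)}$.
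\end{proof}

\end{document}
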